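\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\oo}{\mathfrak o}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Vr}{V_{\mathrm{ram}}}
\newcommand{\Cas}{C^\infty_{c,\mathrm{as}}}
\newcommand{\one}{\mathbf 1}
\newcommand{\sect}{\mathbf s}
\newcommand{\VV}{\mathcal V}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
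\newtheorem{remark}[proposition]{Remark}

\title{The trace formula for covers of connected reductive groups:\\
absolute convergence of the fine geometric expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the fine geometric expansion of the trace formula for a cover of a connected reductive group converges absolutely on the whole Finis--Lapid space of test functions. The sum of the absolute values of its terms is $O((\log N_S)^r)$, where $N_S$ is the product of the residue cardinalities in the chosen set of places $S$ and $r$ is the split semisimple rank. The exponent cannot be lowered in general. For the trivial cover, this bounds Arthur's unipotent coefficients for every reductive group.
\end{abstract}

\begin{flushleft}\small MSC classification: \textbf{11F72}, 11F70.\end{flushleft}

\tableofcontents

\section{Introduction}

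\paragraph{Motivation}
The fine geometric expansion writes the geometric side of the trace formula as a sum of weighted orbital integrals multiplied by global coefficients. It is due to Arthur \cite{Ar85,Ar86} for linear groups and to Li \cite{Li} for covers. Let $G$ be a connected reductive group over a number field $F$, and let $\tilde G\to G(\A)$ be a cover in the sense of \cite[\S3.3]{Li}, unramified outside $\Vr$. The main theorem of \cite{Li} gives an identity
\[
J(f)=\sum_{M\in\mathcal L(M_0)}|W_0^M||W_0^G|^{-1}\sum_\gamma a^{\tilde M}(S,\gamma)\,J_{\tilde M}(\gamma,f)
\]
for anti-specific $f$ of compact support, once the finite set of places $S$ is large in terms of that support. The coefficients come from an existence argument that says nothing about their size. This is an obstacle when the level varies, or when $f$ is a heat kernel or a basic function.

For the coarse expansion of a linear group, Finis and Lapid \cite{FL} proved that $\sum_\oo|J_\oo(f)|$ is a continuous seminorm on the space of functions all of whose derivatives are integrable; see \cite{Wa} for the twisted case. Wong \cite{Wo} states a refined expansion on that space for linear groups, with basic functions absorbed into the coefficients. The convergence input there is \cite{FL}, which does not control the separate terms within one class $\oo$.

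Non-semisimple coefficients have been computed in special cases, for example in \cite{Ch,HW}, and Matz \cite{Ma} bounded them for $\mathrm{GL}(n)$. To our knowledge, no bound in terms of $S$ was known for a general group. For this reason the approximation theorem for analytic torsion in \cite{MM} restricts the primes in the level, and its refinement in \cite{Be} either does the same or assumes a conjectural bound.

\paragraph{The main estimate}
Let $q_v$ be the residue cardinality at a finite place $v$, put $q_v=3$ at the archimedean places, and set
\[
N_S=\prod_{v\in S}q_v,\qquad r=\dim\aaa_0^G,\qquad
\|f\|_{1,\infty}=\int_{G(\A)}\ \sup_{y\in x\Omega_1\cap G(\A)^1}|f(y)|\,dx .
\]
Here $\Omega_1$ is a fixed compact neighbourhood of $1$ (\S\ref{sec:vol}). Take \emph{any} finite set $S\supset\Vr$, and an anti-specific spherical function $h$ outside $S$, with constant terms $h_M$. Then
\begin{equation}\label{eq:exp}
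J(f\otimes h)=\sum_{M\in\mathcal L(M_0)}|W_0^M||W_0^G|^{-1}\sum_{\oo\in\mathcal O^M}\sum_\gamma
a^{\tilde M}_\oo(S,\gamma;h_M)\,J_{\tilde M}(\gamma,f),
\end{equation}
where $\gamma$ runs over the good classes of $M(F_S)$. When $h$ is the unit and $S$ is large, the coefficients are those of \cite{Li}, collected by conjugacy in $M(F_S)$ (Remark \ref{rem:compare}). Our main result, Theorem \ref{thm:main}, is the inequality
\begin{equation}\label{eq:main}
\sum_M\sum_\oo\sum_\gamma\bigl|a^{\tilde M}_\oo(S,\gamma;h_M)\,J_{\tilde M}(\gamma,f)\bigr|
\le C\,(\log N_S)^r\,\|f\otimes h\|_{1,\infty},
\end{equation}
with $C$ independent of $S$, $f$ and $h$. There is no further hypothesis on the group or the cover. It has two consequences.
\begin{itemize}
\item The fine expansion converges absolutely on the Finis--Lapid space, for every cover (Corollary \ref{cor:FL}).
\item For every reductive group, Arthur's unipotent coefficients satisfy $\sum_u|a^G(S,u)|\ll(\log N_S)^r$ when each orbit gives mass $1$ to $\Omega_1$ (Corollary \ref{cor:unip}).
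\end{itemize}

For $G=\mathrm{SL}(2)^r$, the factor $(\log N_S)^r$ cannot be replaced by anything of smaller order than $(\log N_S/\log\log N_S)^r$. We do not close this gap. Replacing it by $o(\log N_S)$ for $\mathrm{SL}(2)$ would prove $L(1,\chi)=o(\log p)$ for the quadratic characters of prime conductor $p$ (\S\ref{sec:opt}). Our constant depends on $F$ and $G$. For $\mathrm{GL}(n)$, the bound of \cite{Ma} on unipotent coefficients is sharper in $S$ and is explicit in $F$.

\paragraph{The method}
As in \cite{Ma}, we use induction on Levi subgroups and isolate the term $M=G$ with test functions. For a general group the number of classes grows with $S$, so we do not separate them one at a time. We test against a smoothing of the \emph{sign} of the coefficients, and show that its level is polynomially bounded. The required uniformity in the place and the class comes from quantifier elimination, an idea of Cluckers, Gordon and Halupczok \cite[Appendix B]{ST}.

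A function of polynomial level can be estimated at a truncation parameter of logarithmic size, and polynomiality in that parameter does the rest, as in \cite{FLM}. This leaves logarithms of the size of the support. We remove them using the decay of spherical functions, with a separate truncation parameter in each simple factor.

\paragraph{Structure of this article}
In \S\ref{sec:prelim} we fix notation and estimate volumes. The local estimates and the test functions occupy \S\ref{sec:local}. In \S\ref{sec:global} we bound the truncated kernel. The main theorem, its consequences and its optimality are proved in \S\ref{sec:fine}.

\paragraph{Conventions}
Unexplained notation and Haar measures are those of \cite{Li}. In particular $K=\prod_vK_v$ is in good position relative to $M_0$, and $\mathcal O^G$ is the set of classes in $G(F)$ for the relation of having conjugate semisimple parts. The set $S$ is always finite and contains $\Vr$.

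The letters $A$ (large) and $\kappa$ (small) denote positive constants that may change from line to line. They and the implied constants depend only on the cover and on the fixed data, unless stated otherwise. We write $C_v$ for such constants when they equal $1$ for almost all $v$; thus $C_v\le q_v^A$.

\section{Covers, heights and volumes}\label{sec:prelim}

\subsection{Covers}
Let $\mu_m$ be the kernel of the cover. The cover is split over $G(F)$, over $K_v$ for $v\notin\Vr$, and over the unipotent elements. The last splitting commutes with conjugation and agrees with the other two \cite[\S\S2.2, 3.1, 3.3]{Li}. A function is \emph{anti-specific} if $f(\zeta\tilde x)=\zeta^{-1}f(\tilde x)$ for $\zeta\in\mu_m$; the subscript ``as'' indicates this. A class is \emph{good} if the centralizer of one of its elements also centralizes the lifts of that element.

For $P=MU$ and a local or adelic function $\phi$, put
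\[
\phi_P(m)=\delta_P(m)^{1/2}\int_K\int_U\phi(k^{-1}muk)\,du\,dk .
\]
Let $\mathcal H^S(\tilde G)$ be the space of compactly supported, anti-specific, $K^S$-bi-invariant functions outside $S$. For $h$ in this space, $h_P$ depends only on $M$, by the Satake isomorphism \cite[\S3.2]{Li}. We denote it by $h_M$.

Fix an embedding $G\subset\mathrm{SL}(n)$, and let $\|\cdot\|_v$ be the maximum of the normalized absolute values of the coordinates. For a subgroup $L$ put
\[
L[\epsilon]=\{g\in L(F_v):\|g-1\|_v\le\epsilon\}.
\]
For $g$ near $1$, let $\sect(g)$ be the $m$-th power of any lift of $\exp(m^{-1}\log g)$. Choose $\mathcal U_v=G[\epsilon_v]$, with $\epsilon_v=q_v^{-1}$ for almost all $v$, on which $\sect$ is defined and such that:
\begin{itemize}
\item $\sect(gg')=\sect(g)\sect(g')$ and $\sect(x^{-1}gx)=x^{-1}\sect(g)x$ whenever all the arguments of $\sect$ lie in $\mathcal U_v$;
\item $\mathcal U_v$ meets the centre of $G_{\mathrm{der}}$ trivially, and $\mathcal U_v\subset K_v$ if $v$ is finite.
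\end{itemize}
This is possible at each place by shrinking, since $\sect$ is the restriction of any local splitting. For almost all $v$, the group $G[q_v^{-1}]$ is pro-$p$ with $p$ prime to $m$ and to the order of that centre, and $\sect$ is the restriction of the splitting of $K_v$. By construction, $\sect$ agrees with the unipotent splitting.

\subsection{Heights and volumes}\label{sec:vol}
Let $G_i$ be the $F$-almost simple factors of $G_{\mathrm{der}}$, and let $r_i$ be their $F$-ranks, so that $r=\sum r_i$. Let $\bar G_i\subset\mathrm{SL}(\g_i)$ be the adjoint groups, and write $x_i$ for the image in $\bar G_i$ of $x\in G$. For vectors and matrices put
\[
\hgt_v(y)=\max(1,\|y\|_v),\qquad \hgt(y)=\prod_v\hgt_v(y).
\]

At each archimedean place fix an invariant Riemannian metric on $G(F_v)/K_v$. Let $\Omega_\varrho$ be the product of the inverse images of the closed balls of radius $\varrho$ about the base points with $\prod_{v<\infty}K_v$. This set is symmetric and $K$-bi-invariant, and $\Omega_\varrho\Omega_{\varrho'}=\Omega_{\varrho+\varrho'}$. For $b\in G(\A)$ put
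\[
B_\varrho=Kb\,\Omega_\varrho=B_{\varrho,S}\times K^Sb^SK^S,\qquad \VV(b)=\vol(B_1).
\]
Define $\VV(b_i)$ in the same way in $\bar G_i$, using a maximal compact subgroup in good position that contains the image of $K_v$ for almost all $v$. An \emph{enlargement} is a set $B'=\mathcal Yb\mathcal Y$, where $\mathcal Y$ is a fixed $K$-bi-invariant compact set.

\begin{lemma}\label{lem:vol}
For an enlargement $B'$ we have $\vol(B')\ll\VV(b)\asymp\prod_i\VV(b_i)$, and $\VV(b_i)\gg1$. For $P=MU\in\mathcal F(M_0)$, the norm on $M(\A)$ satisfies
\[
\|(\one_{B'})_P\|_{1,\infty}\ll\VV(b)\prod_{i:\,G_i\not\subset P}\hgt(b_i)^{-\kappa}.
\]
\end{lemma}

\begin{proof}
At each place the volumes are comparable to the modulus character of a minimal parabolic subgroup, evaluated at the dominant Cartan projection of $b_v$. At almost all places, the volume of $K_vb_vK_v$ is unchanged on passing to the adjoint group. This gives the first assertions.

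By the Iwasawa decomposition, the norm in question is $\ll\vol\{x\in B'':\|H_P(x)\|\le A\}$ for another enlargement $B''$. By taking a geometric mean, it suffices to gain $\hgt(b_i)^{-\kappa}$ for a single $i$. We may then enlarge $P$ so that it contains the other factors. The volume is
\[
\ll\int_{B''}\prod_v\psi_v(x_v)\,dx,\qquad \psi_v(x)=\int_{K_v}e^{\langle\rho_P,H_P(kx)\rangle}\,dk .
\]
Up to a factor $C_v$, $\psi_v(x)$ is the zonal spherical function $\varphi_{-\rho^M}(x_i)$ of $\bar G_i(F_v)$. Here $\rho^M=\frac12(\rho+\rho')$, where $\rho$ and $\rho'$ are the half sums of roots of two minimal $F_v$-parabolic subgroups, contained in $P$ and $\bar P$, which agree in $M$.

The point $\rho^M$ is interior to the convex hull of the Weyl orbit of $\rho$. Otherwise some nonzero vector would be dominant for both minimal parabolic subgroups, and so would be killed by all the roots of $U$. These roots span, because $P$ is proper in every geometric simple factor of $G_i$.

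The hull is symmetric, $\varphi_\lambda\le1$ on it, and $\varphi_\lambda$ is log-convex in $\lambda$. Hence $\varphi_{-\rho^M}\le\varphi_0^{\kappa}$. The exponent is uniform because only finitely many root systems with multiplicities occur.

Finally, $\varphi_0(y)\le C_v\hgt_v(y)^{-\kappa}$. At a fixed place this is Harish-Chandra's estimate. At almost all places, Macdonald's formula \cite{Mac} bounds $\varphi_0$ on the double coset of a dominant cocharacter $\mu$ by $A(1+\|\mu\|)^Aq_v^{-\langle\rho,\mu\rangle}$. This gives the estimate with $C_v=1$ when $q_v$ is large and $\mu\ne0$, and $\varphi_0=1$ when $\mu=0$. Since $\hgt(x_i)\gg\hgt(b_i)$ on $B''$, the lemma follows.
\end{proof}

\section{Local estimates}\label{sec:local}

\subsection{A uniformity principle}
Consider a condition $\mathcal P(c,t,s)$ on $c\in F_v^n$ and real numbers $t,s\ge1$. Call it \emph{elementary} if it is given by one first-order formula, the same for all $v$, of the following kind. The quantifiers range over $F_v$. The atomic formulas compare $|p|_v$ with $|p'|_v$ times an integral power of $t$ or $s$, where $p$ and $p'$ are polynomials over $F$. We also require that $\mathcal P$ remain true when $t$ decreases or $s$ increases.

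\begin{lemma}[cf.\ {\cite[Appendix B]{ST}}]\label{lem:QE}
Let $\mathcal P$ be elementary. Suppose that for every $v$, every $c\in F_v^n$ and every $t$, it holds for some $s$. Then for $c\in F^n$ there are numbers $Q_v(c)\ge q_v$ such that
\begin{equation}\label{eq:Q}
\prod_{v\in S}Q_v(c)\le(N_S\hgt(c))^A\quad\text{for all }S,
\end{equation}
and $\mathcal P(c,t,s)$ holds at $v$ whenever $s\ge(Q_v(c)t)^A$.
\end{lemma}

\begin{proof}
Let $v$ be finite. We may take $t=q_v^a$ and $s=q_v^e$ with integers $a,e\ge0$. We eliminate the quantifiers over the valued field. For almost all $v$ this is done uniformly by Pas's theorem \cite{Pas}. At each remaining place we use its version with higher angular components \cite[\S5]{CH}.

We obtain finitely many polynomials $p_j$ over $F$. The condition becomes a Boolean combination of conditions on $c$ alone and of Presburger conditions on $a$, $e$ and the valuations of those $p_j(c)$ that are nonzero. The least admissible $e$ is therefore given by one of finitely many Presburger functions. Such functions are piecewise linear, so
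\[
e\le A\Bigl(1+a+\sum_{p_j(c)\ne0}|\operatorname{ord}_vp_j(c)|\Bigr).
\]
Put $Q_v(c)=q_v\prod_{p_j(c)\ne0}\max(|p_j(c)|_v,|p_j(c)|_v^{-1})$.

Let $v$ be archimedean. By Tarski--Seidenberg, the infimum of the admissible $s$ is a semialgebraic function of $t$ and of the real and imaginary parts of $c$, defined over the real algebraic numbers. So it is a root of a nonzero polynomial in $s$, obtained by specializing one of finitely many fixed polynomials with algebraic coefficients. For $c\in F^n$ and integral $t$, the specialized coefficients have bounded degree and height at most $(3\hgt(c)t)^A$. Liouville's inequality bounds the root in the same way. Put $Q_v(c)=3\hgt(c)$.

The product formula now gives \eqref{eq:Q}.
\end{proof}

We apply this lemma to finitely many conditions, and let $Q_v(c)$ be the maximum of the resulting numbers.

\subsection{Conjugacy classes}
For $y\in\bar G_i(F_v)$, let $c(y)$ be the vector of coefficients of its characteristic polynomial on $\g_i$. Let $d(y)=\operatorname{rank}(y-1)$ be the dimension of its class. Put
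\[
\hgt_v^*(y)=\max\Bigl(\hgt_v(y),\ \bigl\|{\textstyle\bigwedge^{d(y)}}(y-1)\bigr\|_v^{-1}\Bigr),\qquad
\mathcal K_c(t)=\{y:c(y)=c,\ \hgt^*_v(y)\le t\}.
\]
A fibre of $c(\cdot)$ is a finite union of geometric classes, and its $F_v$-points form finitely many $G_i(F_v)$-orbits. The set $\mathcal K_c(t)$ is compact, and $d$ is locally constant on it. From now on $c$ is $F$-rational in the statements.

\begin{lemma}\label{lem:rigid}
If $y,y'\in\mathcal K_c(t)$ and $\|y-y'\|_v\le(Q_v(c)t)^{-A}$, then $y'=g^{-1}yg$ for some $g\in G_i[1/t]$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:QE}, it suffices to find some admissible distance for fixed $v$, $c$ and $t$. Among the classes of a given dimension in a fibre, each geometric class is open. Orbit maps are submersive. So the orbit of $y$ under any neighbourhood of $1$ contains a neighbourhood of $y$ in $\mathcal K_c(t)$. We conclude by compactness.
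\end{proof}

The next lemma says that an orbital measure has little mass near the boundary of its class.

\begin{lemma}\label{lem:tail}
Let $\mu$ be an invariant measure on a conjugacy class of $G(F_v)$ on which $c(x_i)=c$. Let $E\subset G(F_v)$ be a compact set on which $\hgt_v(x_i)\le t$. Then for all $s\ge1$,
\[
\mu\{x\in E:\hgt_v^*(x_i)>s\}\le(Q_v(c)t)^A\,s^{-\kappa}\,\mu\bigl(E\cdot G_i[1/t]\bigr).
\]
\end{lemma}

\begin{proof}
Write an element of the class as $x=\sigma\exp(Z+Z')$. Here $\sigma$ is its semisimple part, $Z\in\g_i$, and $Z'$ lies in the sum of the other simple factors. Complete $Z$ to an $\mathfrak{sl}_2$-triple in $\g_i^\sigma$, and let $\n$ be the sum of the weight spaces of weight at least $2$. This space depends only on $x_i$.

Call the fibres of the equivariant map $x\mapsto(\sigma,Z',\n)$ \emph{leaves}. The leaf through $x$ consists of the points $x\exp(-Z)\exp(Y)$, where $Y$ runs over the orbit of $Z$ under the stabilizer of $(\sigma,Z',\n)$. This orbit is open in $\n$. By Rao's computation \cite{Rao}, $\mu$ is an integral of the measures $|\varphi(Y)|_v^{1/2}\,dY$ on the leaves. Here $\varphi(Y)$ is the determinant of the map from weight $-1$ to weight $1$ induced by $\ad Y$, so $\varphi$ is a nonzero polynomial of bounded degree. It suffices to prove the inequality on each leaf meeting $E$.

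Consider the following elementary condition $\mathcal P(c,t,s_0)$.
\begin{quote}
Let $y=\theta\exp(\ad Z)$ be the Jordan decomposition of any $y\in\bar G_i(F_v)$ with $c(y)=c$ and $\hgt_v(y)\le t$. Then $\|Z\|_v\le s_0$. Moreover, there is $Y_0\in\n$ with $\|Y_0\|_v\le s_0$ and $\hgt_v^*(\theta\exp\ad Y_0)\le s_0$ such that, for every $Y\in\n$ with $\|Y-Y_0\|_v\le1/s_0$:

(a) $\exp(-Z)\exp(Y)\in G_i[1/t]$;

(b) $Y=\Ad(g)Z$ for some $g\in G_i(F_v)$ that is fixed by $\theta$ and normalizes $\n$.
\end{quote}
Fix $v$, $c$ and $t$. Then $\theta$ is a fixed polynomial in $y$, so $\theta$ and $Z$ are bounded. Semisimple classes are closed, and the stabilizer of $(\theta,\n)$ is cocompact in that of $\theta$. Hence the pairs $(\theta,\n)$ are conjugate to finitely many fixed pairs by elements of a compact set. For a fixed pair, $Z$ lies in a bounded part of finitely many open orbits of the group in (b). Choosing $Y_0$ from a sufficiently fine finite net in each orbit shows that $\mathcal P$ holds for some $s_0$. By Lemma \ref{lem:QE}, it holds for $s_0=(Q_v(c)t)^A$.

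Now take $x\in E$. Let $\mathcal B_0\subset\n$ be the ball of radius $1/s_0$ about $Y_0$, and let $\mathcal B$ be the ball of radius $C_vs_0$ about $0$. We may assume that $\mathcal B$ contains $\mathcal B_0$ and all the $Y$ that give points of $E$. By (a) and (b), $\mathcal B_0$ gives points of the leaf that lie in $E\cdot G_i[1/t]$.

We use the standard sublevel estimate for nonzero polynomials $p$ of bounded degree in boundedly many variables (see \cite[\S2]{KT}):
\[
\vol\{Y\in\mathcal B:|p(Y)|_v\le\epsilon\sup\nolimits_{\mathcal B}|p|_v\}\le q_v^A\epsilon^\kappa\vol(\mathcal B).
\]
Put $\Phi=\vol(\mathcal B)\sup_{\mathcal B}|\varphi|_v^{1/2}$. Since $\vol(\mathcal B_0)\ge s_0^{-A}\vol(\mathcal B)$, the estimate for $p=\varphi$ shows that $\mathcal B_0$ has mass at least $s_0^{-A}\Phi$. Next take for $p$ a coordinate of $\bigwedge^{d(x_i)}(\theta\exp(\ad Y)-1)$ with $|p(Y_0)|_v\ge1/s_0$. For $s\ge t$, the set to be estimated then has mass at most $s_0^As^{-\kappa}\Phi$ on the leaf. For $s<t$ the lemma is trivial.
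\end{proof}

\subsection{Weighted orbital integrals}
Fix $M\in\mathcal L(M_0)$ and $P_1=MU_1\in\mathcal P(M)$. Let $d_i$ be the dimension of the component of $\aaa_M^G$ in the factor $G_i$. Let $\gamma$ be a good class of $M(F_S)$, with a chosen lift and an invariant measure $\mu_\gamma$ that includes the factor $|D^M(\gamma)|^{1/2}$. Assume that $c(\gamma_i)$ is the diagonal image of an $F$-rational point $c_i$, for each $i$.

The positive measure $\mu^G_\gamma(\phi)=\mu_\gamma(\phi_{P_1})$ on $G(F_S)$ is invariant and is carried by finitely many classes. On each of them it is a product of local measures, so Lemma \ref{lem:tail} applies to it one place at a time.

\begin{proposition}[cf.\ {\cite[\S\S3--6]{Ar88}}]\label{prop:weight}
For $f\in\Cas(\tilde G_S)$,
\begin{equation}\label{eq:weight}
J_{\tilde M}(\gamma,f)=\delta_{P_1}(\gamma)^{1/2}\int_{K_S}\int\int_{U_1(F_S)}f(k^{-1}\tilde muk)\,w(mu)\,du\,d\mu_\gamma(\tilde m)\,dk,
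\end{equation}
where, almost everywhere,
\[
|w(\pi)|\ll\prod_i\Bigl(\sum_{v\in S}\log\bigl(Q_v(c_i)\hgt^*_v(\pi_i)\bigr)\Bigr)^{d_i}.
\]
\end{proposition}

\begin{proof}
\emph{The weight before the limit.} By \cite[Th\'eor\`eme 6.3.2]{Li}, the left side is the limit as $a\to1$ of $\sum_Lr^L_M(\gamma,a)J_{\tilde L}(a\gamma,f)$. Fix a cocharacter $\xi$ of $A_M$ with centralizer $M$, and take $a_v=\xi(1+\tau_v)$. For $\pi=mu$, define $n\in U_1(F_S)$ by
\[
n^{-1}amn=a\pi .
\]
This equation also holds in the cover, because the unipotent splitting commutes with conjugation.

Use the Iwasawa decomposition and the change of variables $n\mapsto u$. The sum over $L$ becomes the right side of \eqref{eq:weight}, with $a\gamma$ and $a\tilde m$ in place of $\gamma$ and $\tilde m$, and with a weight $w(a,\pi)$. This weight is the number attached to the $(G,M)$-family $e^{\langle\lambda,Y_P\rangle}$, where
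\[
Y_P=-H_P(n)+\sum_{v\in S}\sum_{\alpha\in\Sigma_P}\log|a_v^\alpha-a_v^{-\alpha}|_v\;Y_{\alpha,v}.
\]
The vectors $Y_{\alpha,v}\in\aaa_M$ come from the definition of $r_M^L$ in \cite[\S5]{Ar88}. Each lies in the simple factor containing $\alpha$. It depends only on the $M(F_v)$-class of the pair formed by the connected centralizer of the semisimple part of $\gamma_v$ and its unipotent part. So it takes finitely many values for each $v$.

By \cite[\S6]{Ar81}, $w(a,\pi)$ is a product over $i$ of fixed homogeneous polynomials of degree $d_i$ in the $i$-components of the $Y_P$.

\emph{Leading coefficients.} Fix $v$ and $i$, and work in $\bar G_i$. Let $P'\supset P$ be a maximal parabolic subgroup. Let $\Lambda$ be the exterior power of the adjoint representation of degree $\dim U_{P'}$, and let $e$ span the line given by $\mathfrak u_{P'}$. Its weight is $\omega=2\rho_{P'}$, and these weights form a basis of the dual of the $i$-component of $\aaa_M^G$. For a $K_v$-invariant norm, within a factor $C_v$ of $\|\cdot\|_v$, we have
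\[
-\langle\omega,H_P(n)\rangle=\log\frac{\|\Theta(\tau,\pi)\|}{\|e\|},\qquad \Theta(\tau,\pi)=\Lambda(n^{-1})e .
\]
The function $\Theta$ is rational. Its denominator is a product of powers of $1+\tau$ and of $\det(1-\Ad(am)^{-1}|\mathfrak u_1)$, which is constant on the geometric class $\mathcal C$ of $m$. So on $\mathcal CU_1$ we can write
\[
\Theta(\tau,\pi)=\tau^{-l}\bigl(W(\pi)+O(\tau)\bigr),
\]
uniformly for bounded $\pi$, with $W$ regular and not identically zero.

Conjugate $a\pi$ by $p=m_1u_1\in P_1$ and let $\tau\to0$. This gives
\[
W(p^{-1}\pi p)=\omega(m_1)\Lambda(p^{-1})W(\pi).
\]
Call $\pi$ \emph{generic} if $\dim G^\pi=\dim M^m$. In general $\dim G^\pi\ge\dim P_1^\pi\ge\dim M^m$. So a generic $\pi$ has a dense $P_1$-orbit in $\mathcal CU_1$, and hence $W(\pi)\ne0$. Generic elements form a dense open subset of $\mathcal CU_1$, by the theory of induced classes \cite[\S1]{Ho}.

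The generic elements of $P_1\cap\mathcal K_c(t)$ form a compact set, on which the class $\mathcal C$ is locally constant. Indeed, $\dim G^\pi$ is locally constant on $\mathcal K_c(t)$, and the inequalities above prevent $m$ from tending to the boundary of its class. So $\|W\|_v^{\pm1}$ is bounded on this set. For generic $\pi$, the vector $W(\pi)$ is the leading Laurent coefficient of $\Theta(\cdot,\pi)$, which is a constructible function of $\pi$. Lemma \ref{lem:QE} therefore gives
\begin{equation}\label{eq:W}
\|W(\pi)\|_v^{\pm1}\le\bigl(Q_v(c_i)\hgt_v^*(\pi_i)\bigr)^A.
\end{equation}

\emph{Passage to the limit.} Take $\tau_v=\tau_{0,v}^j$ with $0<|\tau_{0,v}|_v<1$, and let $j\to\infty$. The error terms in this paragraph may depend on $S$, $\gamma$ and $f$. Call $\pi$ exceptional if $\|W(\pi_v)\|_v\le|\tau_v|_v^{1/2}$ for one of the functions $W$. At the other points of the domain of integration,
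\[
Y_P=jY_P'+Y''_P(\pi)+O(e^{-\kappa j}),
\]
with $Y_P'$ independent of $\pi$. Here $Y''_P$ is a linear combination, with bounded coefficients, of the numbers $\log(\|W(\pi_v)\|/\|e\|)$ and the vectors $\log|2\langle\alpha,\xi\rangle|_v\,Y_{\alpha,v}$.

By \eqref{eq:W} and Lemma \ref{lem:tail}, the exceptional set has measure $O(e^{-\kappa j})$, and all powers of $\|Y''_P\|$ are integrable. Also $Y_P=O(j)$ throughout, because $\hgt_v(n)\ll|\tau_v|_v^{-A}$. Thus the sum over $L$ equals $p(j)+o(1)$, where $p$ is the polynomial obtained by substituting $jY'_P+Y''_P$ for $Y_P$ and $1$ for $a$ elsewhere. Since the limit exists, $p$ is constant, and the limit is $p(0)$.

This proves \eqref{eq:weight}, with $w$ formed from the $Y''_P$. The numbers $\log|2\langle\alpha,\xi\rangle|_v$ vanish outside a fixed finite set of places, so \eqref{eq:W} gives the bound for $w$.
\end{proof}

For a Borel function $\phi\ge0$ on $G(F_S)$, let $|J|_M(\gamma,\phi)$ be the integral \eqref{eq:weight} with $\phi$ and $|w|$ in place of $f$ and $w$. This measure is invariant under conjugation by $K_S$. For $M=G$ it is $\mu_\gamma$.

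\begin{corollary}\label{cor:weight}
If $\hgt(c_i)\ll\hgt(b_i)^A$ for all $i$, then
\[
|J|_M(\gamma,\one_{B_{2,S}})\ll\mu_\gamma\bigl((\one_{B_{3,S}})_{P_1}\bigr)\prod_i\bigl(\log(N_S\hgt(b_i))\bigr)^{d_i}.
\]
\end{corollary}

\begin{proof}
Conjugation by $K_v$ changes $\hgt^*_v$ by a factor at most $C_v$. Put $d=\sum d_i$, which we may assume positive. Lemma \ref{lem:tail}, with $t=(q_v\hgt_v(b_i))^A$, gives
\[
\int_{B_{2,S}}\bigl(\log\hgt_v^*(x_i)\bigr)^d\,d\mu_\gamma^G\ll\bigl(\log(Q_v(c_i)\hgt_v(b_i))\bigr)^d\,\mu^G_\gamma(B_{3,S}).
\]
Apply Minkowski's inequality in $v$, H\"older's inequality in $i$, and \eqref{eq:Q}.
\end{proof}

\subsection{Regular test functions}

\begin{definition}
Let $R=(R_i)$. A function $f\in\Cas(\tilde G_S)$ is \emph{$R$-regular} if $|f|\le\one_{B_{2,S}}$ and the following hold.
\begin{itemize}
\item For each $i$ and each finite $v\in S$, it is right invariant under a group $\sect(G_i[\lambda_{i,v}])$, where $\lambda_{i,v}\le\epsilon_v$ and $\prod_v\lambda_{i,v}^{-1}\le R_i$.
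\item $|f*X_1\cdots X_l|\ll_lR_{i_1}\cdots R_{i_l}$ whenever each $X_j$ belongs to a fixed basis of $\g_{i_j}(F_\infty)$.
\end{itemize}
\end{definition}

Let $\chi:G\to G/\!/G$ be the adjoint quotient. It determines the $c(x_i)$ and the image of $x$ in $G/G_{\mathrm{der}}$.

\begin{proposition}\label{prop:sign}
Let $I=\sum_\gamma a(\gamma)J_{\tilde G}(\gamma,\cdot)$ be a finite sum over distinct good classes of $G(F_S)$, and put $|I|=\sum|a(\gamma)|\mu_\gamma$. Suppose that all these classes have the same $F$-rational image under $\chi$, and that $\hgt(c_i)\ll\hgt(b_i)^A$. Let $1\le\varrho<\varrho+3\eta\le2$. Then there is an $R$-regular function $f$, with $R_i=(N_S\hgt(b_i)/\eta)^A$, such that
\[
|I|(B_{\varrho,S})\le|I(f)|+\tfrac12|I|(B_{\varrho+3\eta,S}).
\]
\end{proposition}

\begin{proof}
Since the classes are good, we can write $I(f)=\int\varepsilon(\tilde x)f(\tilde x)\,d|I|(x)$. Here $\varepsilon$ is defined over these classes, has modulus $1$, is invariant under conjugation, and $\bar\varepsilon$ is anti-specific.

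Put $t_{i,v}=(Q_v(c_i)\hgt_v(b_i))^{A}$ for finite $v$, and $t_{i,v}=(Q_v(c_i)\hgt_v(b_i)/\eta)^{A}$ for archimedean $v$. Let $E$ be the set of $x\in B_{\varrho+2\eta,S}$ that lie in one of the classes and satisfy $\hgt^*_v(x_i)\le t_{i,v}$ for all $i$ and all $v\in S$. Fix $A_0$ with $\sum_{i,v}q_v^{-A_0}\le\frac14$. For $A$ large, Lemma \ref{lem:tail} gives
\begin{equation}\label{eq:bad}
|I|(B_{\varrho+2\eta,S}\setminus E)\le\sum_{i,v}q_v^{-A_0}\,|I|(B_{\varrho+3\eta,S})\le\tfrac14|I|(B_{\varrho+3\eta,S}).
\end{equation}

Put $\lambda_{i,v}=t_{i,v}^{-A'}$ with $A'$ large. Let $\mathcal U$ be the product over $v\in S$ of the neighbourhoods $Z_G^\circ[q_v^{-A'}]\prod_iG_i[\lambda_{i,v}]$. Let $\tilde E$ be the inverse image of $E$. We claim that
\begin{equation}\label{eq:claim}
\tilde x,\tilde x'\in\tilde E,\quad\tilde x'=\tilde x\,\sect(u),\quad u\in\mathcal U\mathcal U^{-1}\quad\Longrightarrow\quad\varepsilon(\tilde x)=\varepsilon(\tilde x').
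\end{equation}
Work at one place $v$. By Lemma \ref{lem:rigid}, $x_i'=g_i^{-1}x_ig_i$ with $g_i\in G_i[t_{i,v}^{-A''}]$, where $A''$ tends to infinity with $A'$. Put $g=\prod g_i$. The action of $x$ on $G_i$ factors algebraically through $x_i$. So for $A'$ large, the elements $g$, $x^{-1}gx$, $u'=x^{-1}g^{-1}xg$ and $u'^{-1}u$ all lie in $\mathcal U_v$.

The elements $xu$ and $xu'$ have the same image in each $\bar G_i$ and in $G/G_{\mathrm{der}}$. Thus $u'^{-1}u$ is central in $G_{\mathrm{der}}$, and hence trivial. The properties of $\sect$ give $g^{-1}\tilde xg=\tilde x\,\sect(u')=\tilde x'$. This proves \eqref{eq:claim}.

We may therefore define an anti-specific function $f_0$ by $f_0(\tilde x\,\sect(u))=\bar\varepsilon(\tilde x)$ for $\tilde x\in\tilde E$ and $u\in\mathcal U$, and by zero elsewhere. Put
\[
f_1(\tilde x)=\int f_0(\tilde x\,\sect(u))\,d\nu(u).
\]
Here $\nu$ is a product of probability measures on the factors of $\mathcal U$: Haar measures at the finite places, and rescaled smooth bumps at the archimedean places. Then $|f_1|\le1$, and $f_1=\bar\varepsilon$ on $\tilde E$.

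Let $0\le\psi\le1$ be a smooth function that equals $1$ on $B_{\varrho,S}$ and is supported in $B_{\varrho+2\eta,S}$. We take it right invariant under $K_v$ for finite $v$, with derivatives of order $l$ bounded by $O_l(\eta^{-l})$. By \eqref{eq:Q}, the function $f=\psi f_1$ is $R$-regular. Finally,
\[
\operatorname{Re}I(f)\ge|I|(B_{\varrho,S})-2|I|(B_{\varrho+2\eta,S}\setminus E),
\]
and \eqref{eq:bad} completes the proof.
\end{proof}

\section{The truncated kernel}\label{sec:global}

Let $T_0$ be the canonical truncation parameter, so that $J=J^{T_0}$. Let $T_i$ be the vector in the $i$-component of $\aaa_0^G$ on which every simple root of $G_i$ equals $1$. We use Arthur's functions $F^P$ and $\sigma_1^2$ \cite[\S6]{Ar78}.

\subsection{Counting rational points}
The following result concerns linear groups only. It is stated in \cite{FL} over $\Q$, and applies over $F$ by restriction of scalars.

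\begin{theorem}[Finis--Lapid {\cite[\S1]{FL}}]\label{thm:FL}
Fix an open compact subgroup $K'$ of the finite adelic points of $G$. There is a seminorm $\mathcal N(\Phi)=\sum_X\|\Phi*X\|_{L^1(G(\A)^1)}$, with $X$ in a finite set of invariant differential operators, with the following property. For right $K'$-invariant $\Phi\in C_c^\infty(G(\A)^1)$ we have $|J(\Phi)|\le\mathcal N(\Phi)$, and
\[
\Bigl|J^T(\Phi)-\int_{G(F)\backslash G(\A)^1}F^G(x,T)\sum_{\gamma\in G(F)}\Phi(x^{-1}\gamma x)\,dx\Bigr|\le\mathcal N(\Phi)(1+\|T\|)^Ae^{-d(T)}
\]
whenever $d(T)=\min_{\alpha\in\Delta_0}\alpha(T)$ exceeds a fixed constant.
\end{theorem}

Fix a constant $C_0$. Let $\mathfrak S_i(t)$ be the set of $H$ in the $i$-component of $\aaa_0^G$ with $\alpha(H)\ge-C_0$ for all simple roots and $\varpi(H-T_0-tT_i)\le0$ for all fundamental weights of $G_i$. Write $a=\exp H$ and $\delta_0=\delta_{P_0}$.

\begin{lemma}\label{lem:count}
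For $t\ge1$ and an enlargement $B_i'$ about $b_i$ in $\bar G_i(\A)$,
\[
\int_{\mathfrak S_i(t)}\#\{\gamma\in\bar G_i(F):a^{-1}\gamma a\in B'_i\}\,\delta_0(a)^{-1}\,dH\ll\VV(b_i)\bigl(1+t^{r_i}\hgt(b_i)^{-\kappa}\bigr).
\]
\end{lemma}

\begin{proof}
We work in $\bar G_i$. A point of a Siegel set has the form $ay$, with $y$ in a fixed compact set. Choose $\Phi\ge0$ with $\Phi\ge1$ on all the sets $y^{-1}B_i'y$, by convolving the characteristic function of an enlargement with a fixed bump. Each derivative of $\Phi$ is then bounded by a multiple of $\one_{B''}$, for another enlargement $B''$.

A Siegel set covers the quotient with bounded multiplicity. So the left side is $\ll$ the integral in Theorem \ref{thm:FL} at $T=(t+A)T_i$. By that theorem and Lemma \ref{lem:vol}, this integral is $J^T(\Phi)+O(\VV(b_i))$.

By \cite[\S2]{Ar81},
\[
J^T(\Phi)=\sum_{Q\supset P_0}p_Q(T)\,J^{M_Q}(\Phi_Q),
\]
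where $p_Q$ is a fixed polynomial of degree at most $r_i$, equal to $1$ when $Q=\bar G_i$. The term $Q=\bar G_i$ is $O(\VV(b_i))$. For proper $Q$, the derivatives of $\Phi_Q$ are bounded by multiples of $(\one_{B''})_Q$. Theorem \ref{thm:FL} for $M_Q$ and Lemma \ref{lem:vol} then give $J^{M_Q}(\Phi_Q)\ll\VV(b_i)\hgt(b_i)^{-\kappa}$.
\end{proof}

\subsection{The estimate on the cover}

\begin{proposition}[cf.\ {\cite[\S7]{Ar78}}]\label{prop:global}
Let $h\in\mathcal H^S(\tilde G)$ be supported over $K^Sb^SK^S$, with $|h|\le1$. Let $R_i\ge3\hgt(b_i)$, and let $(f_\oo)$ be a finite family of $R$-regular functions indexed by distinct classes $\oo\in\mathcal O^G$. Then
\[
\sum_\oo|J_\oo(f_\oo\otimes h)|\ll\VV(b)\prod_i\bigl(1+(\log R_i)^{r_i}\hgt(b_i)^{-\kappa}\bigr).
\]
\end{proposition}

\begin{proof}
\emph{Interpolation.} The integral of the truncated kernel $k^T_\oo$ converges absolutely and equals the polynomial $J^T_\oo$ for \emph{every} $T$. To see this, expand $k_\oo^T$ about a sufficiently regular $T'$ by means of the functions $\Gamma_Q(\cdot,T-T')$, which have compact support \cite[\S2]{Ar81}.

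Put $T=T_0+\sum t_iT_i$ and $L_i=A_1\log R_i$, with $A_1$ large. The value of $J^T_\oo$ at $t=0$ is a fixed linear combination of its values at the points $t_i=j_iL_i$, where $1\le j_i\le r+1$. So it suffices to prove, for $t_i\ge L_i$, that
\begin{equation}\label{eq:kT}
\sum_\oo\int_{G(F)\backslash G(\A)^1}|k^T_\oo(x)|\,dx\ll\prod_i\VV(b_i)\bigl(1+t_i^{r_i}\hgt(b_i)^{-\kappa}\bigr).
\end{equation}

\emph{Reduction theory.} Apply the partition of \cite[\S\S6--7]{Ar78}, which does not involve the cover. It bounds the left side of \eqref{eq:kT} by the sum over standard $P_1\subset P_2$ of
\[
\int_{P_1(F)\backslash G(\A)^1}F^{P_1}(x,T)\,\sigma_1^2(H_{P_1}(x)-T)\sum_\oo\Bigl|\sum_{P_1\subset P\subset P_2}(-1)^{\dim A_P/A_G}K_{P,\oo}(x,x)\Bigr|\,dx .
\]
Write $P_j=M_jU_j$, and let $\mathcal I$ be the set of $i$ with $G_i\not\subset P_1$. The integrand vanishes unless $P_1\cap G_i\ne P_2\cap G_i$ for every $i\in\mathcal I$.

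Modulo $U_2(\A)$, we may take $x=ay$ with $a=\exp H$ and $y$ in a fixed compact set, and integrate against $\delta_0(a)^{-1}dH$. Here $\alpha(H)\ge-C_0$ for $\alpha\in\Delta_0^{P_2}$, and $H_j\in\mathfrak S_j(t_j)$ for $j\notin\mathcal I$. For $i\in\mathcal I$, each $\alpha\in\Delta_0^{P_2}\setminus\Delta_0^{P_1}$ in the factor $i$ satisfies $\alpha(H)\ge\alpha(T)$. Let $\ell_i$ be the largest of these values $\alpha(H)$. By \cite[Corollary 6.2]{Ar78},
\[
t_i\ll\ell_i,\qquad\|H_i\|\ll\ell_i .
\]

If $\gamma\in M_P(F)$ contributes to $K_{P,\oo}$, then $a^{-1}\gamma ua$ lies in an enlargement $B'$ for some $u\in U_P(\A)$. We claim that $\gamma\in P_1$. If not, $\gamma$ lies outside the maximal standard parabolic subgroup $P_\alpha$ for some $\alpha\in\Delta_0^P\setminus\Delta_0^{P_1}$, say in the factor $i$. Let $e$ span the top exterior power of $\mathfrak u_{P_\alpha}$, with weight $\omega$. Then $\gamma ue=\gamma e$ has a nonzero rational component of weight $\omega-\beta$, where $\beta$ is a sum of roots in $\Delta_0^P$ that involves $\alpha$. The product formula gives
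\[
e^{t_i}\ll e^{\beta(H)}\ll\hgt(a^{-1}\gamma uae)\ll\hgt(b_i)^A,
\]
which is impossible when $A_1$ is large.

\emph{Poisson summation.} For $\gamma\in M_1(F)$, the coset $\gamma U_1(F)$ lies in a single class $\oo$. The rational and unipotent splittings agree on $U_1(F)$, so Poisson summation applies on the cover. Up to sign, the alternating sum becomes
\[
\delta_{P_1}(a)\sum_{\gamma\in M_1(F)\cap\oo}\ \sum_\zeta\int_{\mathfrak u_1(\A)}g_\gamma(X)\,\psi(\langle\zeta,\Ad(a)X\rangle)\,dX,
\]
where $\psi$ is a nontrivial character of $F\backslash\A$ and
\[
g_\gamma(X)=(f_\oo\otimes h)(y^{-1}a^{-1}\gamma a\exp(X)y).
\]
The sum is over the rational linear forms $\zeta$ on $\mathfrak u_1/\mathfrak u_2$ that, for each $\alpha\in\Delta_0^{P_2}\setminus\Delta_0^{P_1}$, are nonzero on the space of some root involving $\alpha$.

On the support of $g_\gamma$ we have $a^{-1}\gamma a\exp X\in B'$. So in each factor $i\in\mathcal I$, both $a^{-1}\gamma a$ and $X$ have local heights at most $C_v\hgt_v(b_i)^A$. By $R$-regularity, $g_\gamma$ is invariant in that factor under a principal congruence lattice of level at most $R_i^A$ in the finite adeles. Each archimedean derivative in that factor costs at most $R_i^A$.

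Hence only those $\zeta$ contribute whose $i$-component $\zeta_i$ has denominator at most $R_i^A$. For these, the archimedean norm of $\zeta_i\circ\Ad(a)$ is
\[
\gg\max\bigl(\|\zeta_i\|,\ R_i^{-A}e^{\kappa\ell_i}\bigr).
\]
Integrating by parts, we find that the sum over $\zeta$ is $\ll_N\prod_{i\in\mathcal I}(R_i^Ae^{-\kappa\ell_i})^N$ for every large $N$, with $A$ and $\kappa$ independent of $N$. Since $\ell_i\gg A_1\log R_i$, this is $\ll_N\prod_{i\in\mathcal I}e^{-N\ell_i}$ for every $N$, once $A_1$ is large.

\emph{Counting.} It remains to count the $\gamma\in M_1(F)$ with $g_\gamma\ne0$, over all $\oo$ at once.
\begin{itemize}
\item For $i\in\mathcal I$, we have $\hgt(\gamma_i)\le e^{A\ell_i}$. This leaves at most $e^{A\ell_i}$ choices for $\gamma_i$.
\item For $j\notin\mathcal I$, the element $a_j^{-1}\gamma_ja_j$ lies in an enlargement about $b_j$.
\item The image of $\gamma$ in $G/G_{\mathrm{der}}$ lies in a translate of a fixed compact set. This leaves $O(1)$ choices for it.
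\end{itemize}
These data determine $\gamma$ up to the finite centre of $G_{\mathrm{der}}$. The integral over $H$ now factors. For $N$ large, each factor with $i\in\mathcal I$ is $O(1)$, and hence $O(\VV(b_i))$. Each factor with $j\notin\mathcal I$ is bounded by Lemma \ref{lem:count}. This proves \eqref{eq:kT}, including the term $P_1=G$, for which $\mathcal I$ is empty.
\end{proof}

\section{The fine geometric expansion}\label{sec:fine}

\subsection{The coefficients}
We first construct the expansion for a fixed $S$, by Arthur's invariance argument \cite{Ar85}. For the unit of $\mathcal H^S$, such expansions appear in \cite[\S2]{Ar02} and \cite[\S5.2]{Li4}. For linear groups and basic functions, compare \cite{Wo}.

Choose a lift and an invariant measure for each good class $\gamma$ of each $M(F_S)$. The products of coefficients and orbital integrals below do not depend on these choices. Write $\chi_M$ for the adjoint quotient of $M$. It is constant on each $\oo\in\mathcal O^M$.

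\begin{proposition}\label{prop:exist}
There are unique numbers $a_\oo^{\tilde M}(S,\gamma;h)$, for $M\in\mathcal L(M_0)$, $\oo\in\mathcal O^M$ and $h\in\mathcal H^S(\tilde M)$, with the following properties.
\begin{enumerate}
\item They vanish unless $\chi_M(\gamma)$ is the $S$-component of $\chi_M(\oo)$ and the remaining component of $\chi_M(\oo)$ lies in $\chi_M(\Supp h)$.
\item For $L\in\mathcal L(M_0)$, $\oo\in\mathcal O^L$, $h\in\mathcal H^S(\tilde L)$ and $f\in\Cas(\tilde L_S)$,
\begin{equation}\label{eq:exp-o}
J^{\tilde L}_\oo(f\otimes h)=\sum_{M\subset L}|W_0^M||W_0^L|^{-1}\sum_{\oo'\mapsto\oo}\sum_\gamma a^{\tilde M}_{\oo'}(S,\gamma;h_M)\,J^{\tilde L}_{\tilde M}(\gamma,f).
\end{equation}
\end{enumerate}
They are linear in $h$, and the sum in \eqref{eq:exp-o} is finite.
\end{proposition}

\begin{proof}
By induction we may take $L=G$ and assume the assertion for the proper Levi subgroups. Let $I_\oo(f)$ be the left side of \eqref{eq:exp-o} minus the terms with $M\ne G$.

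Apply \cite[Th\'eor\`eme 6.5.8]{Li} with a set $S'\supset S$ that is large in terms of $\oo$ and $h$. It writes $J_\oo(f\otimes h)$ as a finite sum of weighted orbital integrals on $\tilde G_{S'}$, at elements of $\oo$ whose semisimple parts lie in $K_v$ for $v\notin S'$. By Proposition \ref{prop:weight}, $f\mapsto J_\oo(f\otimes h)$ is therefore a Radon measure carried by the fibre of $\chi$ over $\chi(\oo)$. It vanishes unless the component of $\chi(\oo)$ outside $S$ lies in $\chi(\Supp h)$. The subtracted terms have the same properties, since $\chi(\Supp h_M)\subset\chi(\Supp h)$.

For $y\in G(F_S)$, the formulas \cite[Th\'eor\`eme 6.1.5, Proposition 6.4.4]{Li} read
\begin{align*}
J_\oo(f^y\otimes h)&=\sum_{Q\in\mathcal F(M_0)}|W_0^{M_Q}||W_0^G|^{-1}J_\oo^{\tilde M_Q}(f_{Q,y}\otimes h_{M_Q}),\\
J_{\tilde M}(\gamma,f^y)&=\sum_{Q\in\mathcal F(M)}J^{\tilde M_Q}_{\tilde M}(\gamma,f_{Q,y}).
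\end{align*}
In $I_\oo(f^y)$, the terms with $Q\ne G$ cancel by \eqref{eq:exp-o} for $M_Q$. So $I_\oo$ is an invariant measure carried by finitely many classes. On anti-specific functions, it is a unique linear combination of the orbital integrals over the good ones. This defines $a_\oo^{\tilde G}$.
\end{proof}

\begin{remark}\label{rem:compare}
Let $h$ be the unit, and let $S$ be large in terms of $\oo$. By uniqueness, the term of $\gamma$ is the sum of the terms of \cite[Th\'eor\`eme 6.5.8]{Li} for those $(M,S)$-classes in $\oo$ that are conjugate to $\gamma$ in $M(F_S)$. There is at most one such class if the semisimple elements of $\oo$ have connected centralizers in $M$. For the unipotent class and the trivial cover, we recover the coefficients $a^M(S,u)$ of \cite[Theorem 8.1]{Ar85}, for every $S\supset\Vr$.
\end{remark}

\subsection{Absolute convergence}

\begin{theorem}\label{thm:main}
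There is a constant $C$ with the following property. For every finite $S\supset\Vr$, every $h\in\mathcal H^S(\tilde G)$ and every Borel function $\phi\ge0$ on $G(F_S)$,
\[
\sum_{M\in\mathcal L(M_0)}\sum_{\oo\in\mathcal O^M}\sum_\gamma|a_\oo^{\tilde M}(S,\gamma;h_M)|\;|J|_M(\gamma,\phi)\le C(\log N_S)^r\,\|\phi\otimes h\|_{1,\infty}.
\]
In particular, \eqref{eq:exp} and \eqref{eq:main} hold for all $f\in\Cas(\tilde G_S)$.
\end{theorem}

\begin{proof}
Assume the theorem for the proper Levi subgroups. The norm is additive over the $K^S$-double cosets in the support of $h$. So we may suppose that $|h|$ is the characteristic function of $K^Sb^SK^S$. Denote the left side by $\mathfrak m(\phi)=\sum_M\mathfrak m_M(\phi)$. We first show that, for every $b_S\in G(F_S)$ and $b=(b_S,b^S)$,
\begin{equation}\label{eq:cell}
\mathfrak m(B_{1,S})\ll(\log N_S)^r\,\VV(b).
\end{equation}
If a class $\oo$ contributes to $\mathfrak m(B_{2,S})$, then $\chi(\oo)\in\chi(B_2)$ by Proposition \ref{prop:exist}. Hence $\hgt(c_i)\ll\hgt(b_i)^A$, as the results of \S\ref{sec:local} require.

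\emph{Proper Levi subgroups.} Let $M\ne G$ and $P\in\mathcal P(M)$. Apply Corollary \ref{cor:weight}, and then the theorem for $\tilde M$, whose rank is $r-\sum d_i$. Since $(\one_{B_{3,S}})_P\otimes|h_M|\le(\one_{B_3})_P$, we obtain
\[
\mathfrak m_M(B_{2,S})\ll\prod_i\bigl(\log(N_S\hgt(b_i))\bigr)^{d_i}\,(\log N_S)^{r-\sum d_i}\,\|(\one_{B_3})_P\|_{1,\infty}.
\]
Lemma \ref{lem:vol} supplies a factor $\hgt(b_i)^{-\kappa}$ for each $i$ with $d_i>0$. Therefore
\begin{equation}\label{eq:levi}
\mathfrak m_M(B_{2,S})\ll(\log N_S)^r\,\VV(b).
\end{equation}

\emph{The term $M=G$.} Take any finite set of contributing classes $\oo\in\mathcal O^G$. Let $I_\oo$ be the term $M=G$ in \eqref{eq:exp-o}, and put
\[
\mathsf m(\varrho)=\sum_\oo|I_\oo|(B_{\varrho,S})\qquad(1\le\varrho\le2).
\]
This is finite. Proposition \ref{prop:sign} gives $R$-regular functions $f_\oo$ with
\[
\mathsf m(\varrho)\le\sum_\oo|I_\oo(f_\oo)|+\tfrac12\mathsf m(\varrho+3\eta).
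\]
By \eqref{eq:exp-o},
\[
\sum_\oo|I_\oo(f_\oo)|\le\sum_\oo|J_\oo(f_\oo\otimes h)|+\sum_{M\ne G}\mathfrak m_M(B_{2,S}).
\]
Here $\log R_i\ll\log(N_S/\eta)+\log\hgt(b_i)$. In Proposition \ref{prop:global}, the powers of $\log\hgt(b_i)$ are absorbed by $\hgt(b_i)^{-\kappa}$. Together with \eqref{eq:levi}, this gives
\[
\mathsf m(\varrho)\le A\,\VV(b)\bigl(\log(N_S/\eta)\bigr)^r+\tfrac12\mathsf m(\varrho+3\eta).
\]
Iterate along the radii $\varrho_j=2-2^{-j}$, for $j\ge0$. Since $\mathsf m(2)<\infty$, we find
\[
\mathsf m(1)\ll\VV(b)\sum_{j\ge0}2^{-j}(\log N_S+j)^r\ll\VV(b)(\log N_S)^r .
\]
The bound is independent of the finite set of classes, so \eqref{eq:cell} follows.

\emph{General functions.} For the rest of the proof, $\Omega_\varrho$ denotes its $S$-component, whose volume does not depend on $S$. Put
\[
\psi_\varrho(y)=\vol\{k\in K_S:y\in kb_S\Omega_\varrho\}.
\]
The measure $\mathfrak m$ is invariant under conjugation by $K_S$, so $\mathfrak m(b_S\Omega_1)=\mathfrak m(\psi_1)$. If $\psi_1(y)>0$, then $y\in B_{1,S}$, and $\psi_3\ge\psi_1(y)$ on $K_Sy\Omega_2\supset B_{1,S}$. As $\int\psi_3=\vol(\Omega_3)$, it follows that $\psi_1\ll\one_{B_{1,S}}/\vol(B_{1,S})$. Thus \eqref{eq:cell} gives
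\[
\mathfrak m(b_S\Omega_1)\ll(\log N_S)^r\vol(K^Sb^SK^S)\qquad\text{for every }b_S .
\]

By Proposition \ref{prop:exist}, $\mathfrak m$ is carried by the set of $y$ with $(y,b^S)\in G(\A)^1$. Let $\phi^\#(x)$ be the supremum of $\phi$ over such $y$ in $x\Omega_1$. For these $y$ we have
\[
\phi(y)\le\vol(\Omega_1)^{-1}\int\phi^\#(x)\,\one_{x\Omega_1}(y)\,dx .
\]
Integrating against $\mathfrak m$ proves the inequality, because $\|\phi\otimes h\|_{1,\infty}=\vol(K^Sb^SK^S)\int\phi^\#$. Summing \eqref{eq:exp-o} over $\oo$ then gives \eqref{eq:exp}.
\end{proof}

\subsection{Consequences}
Let $\mathcal C_{\mathrm{as}}(\tilde G^1)$ be the analogue of the space of \cite{FL}. It consists of the smooth anti-specific functions that are right invariant under some open compact subgroup at the finite places, and all of whose left invariant derivatives are integrable.

Let $f$ belong to this space, and choose $S$ so that $f$ is right $K^S$-invariant. Its average under conjugation by $K^S$ is the restriction to $\tilde G^1$ of a sum $\sum_\lambda f_\lambda\otimes h_\lambda$, where the $h_\lambda\in\mathcal H^S(\tilde G)$ are supported over distinct double cosets.

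\begin{corollary}\label{cor:FL}
The distribution $J$ extends continuously to $\mathcal C_{\mathrm{as}}(\tilde G^1)$, and the extension is
\[
J(f)=\sum_\lambda\sum_M|W_0^M||W_0^G|^{-1}\sum_\oo\sum_\gamma a_\oo^{\tilde M}(S,\gamma;(h_\lambda)_M)\,J_{\tilde M}(\gamma,f_\lambda).
\]
The integrals \eqref{eq:weight} in the nonzero terms converge absolutely. So does the whole series, and the sum of the absolute values of its terms is at most $C(\log N_S)^r\|f\|_{1,\infty}$.
\end{corollary}

\begin{proof}
We have $\sum_\lambda\|f_\lambda\otimes h_\lambda\|_{1,\infty}\le\|f\|_{1,\infty}$. By Sobolev's inequality, the right side is a continuous seminorm at each level. So Theorem \ref{thm:main} gives the convergence, the bound and the continuity. Since $J$ is invariant under conjugation by $K$, the series equals $J(f)$ on the dense subspace of compactly supported functions.
\end{proof}

\begin{corollary}\label{cor:unip}
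Let $G$ be any connected reductive group over $F$, with the trivial cover. Normalize the invariant measure on each unipotent class $u$ of $G(F_S)$ so that the $S$-component of $\Omega_1$ has mass $1$. Then, uniformly in $S\supset\Vr$,
\[
\sum_u|a^G(S,u)|\ll(\log N_S)^r .
\]
\end{corollary}

\begin{proof}
Every unipotent class meets every neighbourhood of $1$, so the normalization is possible. Apply Theorem \ref{thm:main} with $\phi\otimes h=\one_{\Omega_1}$, and use Remark \ref{rem:compare}.
\end{proof}

\subsection{Optimality of the exponent}\label{sec:opt}

\begin{proposition}
Let $G=\mathrm{SL}(2)^r$ over $\Q$, with the trivial cover, and let $h$ be the unit. There are sets $S$ with $N_S\to\infty$, and functions $f\in C_c^\infty(G(\Q_S))$, such that $\|f\otimes h\|_{1,\infty}\ll1$ and
\[
|J(f\otimes h)|\gg\Bigl(\frac{\log N_S}{\log\log N_S}\Bigr)^r .
\]
\end{proposition}

\begin{proof}
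The distribution $J$ is multiplicative on products, so we may take $r=1$. Let $N$ be a product of $l$ distinct odd primes, and let $S$ consist of $\infty$ and these primes. Let $\phi$ be a function on $(\Z/N)^\times$ modulo squares, with mean zero and $|\phi|\le1$. Extend it by zero to $\Z/N$.

Write $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. Let $f_\infty\ge0$ be a fixed bump, positive at $n(1)$ and supported close to it. For $g\in\prod_{p\mid N}\mathrm{SL}(2,\Z_p)$, put $f_N(g)=\phi(x)$ if the reduction of $g$ modulo $N$ is conjugate to $n(x)$ with $x$ a unit. Put $f_N=0$ elsewhere, and let $f=f_\infty\otimes f_N$. Then $\|f\otimes h\|_{1,\infty}\ll1$.

Only elements of trace $2$ contribute to $J(f\otimes h)$, and $f(1)=0$. The average of $f\otimes h$ over the $K$-conjugates of $n(x)$ is $\Psi_\infty(x_\infty)\phi(x_{\mathrm{fin}})\one_{\hat\Z}(x_{\mathrm{fin}})$, where $\Psi_\infty\ge0$ is a fixed bump on the positive reals. Its integral over $\A$ is zero, so the truncation term vanishes. Unfolding gives
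\begin{equation}\label{eq:L}
J(f\otimes h)=C_1\int_0^\infty\sum_{n\ge1}\Psi_\infty(t^2n)\phi(n)\,t\,dt=C_2\sum_{n\ge1}\frac{\phi(n)}n,
\end{equation}
where $C_1,C_2>0$ do not depend on $N$ or $\phi$.

Let $N$ be the product of the primes in $(y,2y]$, so that $l\asymp\log N/\log\log N$. Let $\mathcal E$ be the set of square classes of the positive integers $n\le2^{l/2}$ prime to $N$. Take $\phi=\one_{\mathcal E}-2^{-l}|\mathcal E|$ on the units. By partial summation, the terms with $n>N$ contribute $O(1)$. Hence
\[
\sum_{n\ge1}\frac{\phi(n)}n\ge\sum_{\substack{n\le2^{l/2}\\(n,N)=1}}\frac1n-2^{-l/2}(1+\log N)-O(1).
\]
The first sum on the right is at least $\prod_{p\mid N}(1-1/p)\cdot\log2^{l/2}$, which is $\gg l$. This proves the proposition.
\end{proof}

\begin{remark}
Take $N=p$ in \eqref{eq:L}, and let $\phi$ be the Legendre symbol. Then Theorem \ref{thm:main} gives the classical bound $L(1,\phi)\ll\log p$. So replacing $\log N_S$ by $o(\log N_S)$ in the theorem, even for $\mathrm{SL}(2)$ over $\Q$, would improve the order of magnitude of that bound.
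\end{remark}

\begin{thebibliography}{99}
\bibitem{Ar78} J.~Arthur, A trace formula for reductive groups I, \emph{Duke Math. J.} 45 (1978).
\bibitem{Ar81} J.~Arthur, The trace formula in invariant form, \emph{Ann. of Math.} 114 (1981).
\bibitem{Ar85} J.~Arthur, A measure on the unipotent variety, \emph{Canad. J. Math.} 37 (1985).
\bibitem{Ar86} J.~Arthur, On a family of distributions obtained from orbits, \emph{Canad. J. Math.} 38 (1986).
\bibitem{Ar88} J.~Arthur, The local behaviour of weighted orbital integrals, \emph{Duke Math. J.} 56 (1988).
\bibitem{Ar02} J.~Arthur, A stable trace formula I, \emph{J. Inst. Math. Jussieu} 1 (2002).
\bibitem{Be} T.~Berland, Asymptotic behaviour of analytic torsion and cohomological torsion for $\Q$-rank $1$ arithmetic groups, arXiv:2604.22711.
\bibitem{Ch} P.-H.~Chaudouard, Sur la contribution unipotente dans la formule des traces d'Arthur pour les groupes g\'en\'eraux lin\'eaires, \emph{Israel J. Math.} 218 (2017).
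\bibitem{CH} R.~Cluckers and I.~Halupczok, Integration of functions of motivic exponential class, uniform in all non-archimedean local fields of characteristic zero, arXiv:1510.08250.
\bibitem{FL} T.~Finis and E.~Lapid, On the continuity of the geometric side of the trace formula, \emph{Acta Math. Vietnam.} 41 (2016); arXiv:1512.08753.
\bibitem{FLM} T.~Finis, E.~Lapid and W.~M\"uller, Limit multiplicities for principal congruence subgroups of $\mathrm{GL}(n)$ and $\mathrm{SL}(n)$, \emph{J. Inst. Math. Jussieu} 14 (2015).
\bibitem{Ho} W.~Hoffmann, Induced conjugacy classes, prehomogeneous varieties, and canonical parabolic subgroups, arXiv:1206.3068.
\bibitem{HW} W.~Hoffmann and S.~Wakatsuki, On the geometric side of the Arthur trace formula for the symplectic group of rank 2, arXiv:1310.0541.
\bibitem{KT} D.~Kleinbock and G.~Tomanov, Flows on $S$-arithmetic homogeneous spaces and applications to metric Diophantine approximation, \emph{Comment. Math. Helv.} 82 (2007).
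\bibitem{Li} W.-W.~Li, La formule des traces pour les rev\^etements de groupes r\'eductifs connexes. I. Le d\'eveloppement g\'eom\'etrique fin, arXiv:1004.4011.
\bibitem{Li4} W.-W.~Li, La formule des traces pour les rev\^etements de groupes r\'eductifs connexes. IV. Distributions invariantes, arXiv:1209.4156.
\bibitem{Mac} I.~G.~Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras, 1971.
\bibitem{Ma} J.~Matz, Bounds for global coefficients in the fine geometric expansion of Arthur's trace formula for $\mathrm{GL}(n)$, \emph{Israel J. Math.} 205 (2015); arXiv:1308.5392.
\bibitem{MM} J.~Matz and W.~M\"uller, Analytic torsion for arithmetic locally symmetric manifolds and approximation of $L^2$-torsion, arXiv:2002.04598.
\bibitem{Pas} J.~Pas, Uniform $p$-adic cell decomposition and local zeta functions, \emph{J. reine angew. Math.} 399 (1989).
\bibitem{Rao} R.~Ranga Rao, Orbital integrals in reductive groups, \emph{Ann. of Math.} 96 (1972).
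\bibitem{ST} S.~W.~Shin and N.~Templier, Sato--Tate theorem for families and low-lying zeros of automorphic $L$-functions, with appendices by R.~Kottwitz and by R.~Cluckers, J.~Gordon and I.~Halupczok, \emph{Invent. Math.} 203 (2016).
\bibitem{Wa} S.~Wakatsuki, On the continuity of the geometric side of the twisted trace formula, arXiv:2611.19744.
\bibitem{Wo} T.~A.~Wong, A weighted invariant trace formula, arXiv:2105.08754.
\end{thebibliography}

\end{document}
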